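\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbf G}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}

\title{Hyperbolic manifolds with every set of cusp sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n\ge4$, we realize every finite set of closed flat $(n-1)$-manifolds as the exact set of cusp types of a finite-volume hyperbolic $n$-manifold, which can be taken with non-empty compact totally geodesic boundary. The main tool is a way of removing cusps: a geometrically finite subgroup of a non-uniform arithmetic lattice, with cusps of maximal rank, is virtually contained in a lattice with no new cusp sections. In particular, convex cocompact subgroups are virtually contained in cocompact lattices.
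\end{abstract}

\maketitle

\section{Introduction}

The section of a cusp of a finite-volume hyperbolic $n$-manifold is a closed flat $(n-1)$-manifold, defined up to similarity. Its diffeomorphism class is called the \emph{type} of the cusp. Every closed flat manifold is the type of some cusp: this was proved by Nimershiem~\cite{N} for $n=4$, by Long and Reid~\cite{LR} for orbifolds, and by McReynolds~\cite{McR} in general. These results say nothing about the remaining cusps.

In dimension $4$ one can control all the cusps at once. After the work of Kolpakov and Martelli~\cite{KM} and of Ferrari, Kolpakov and Slavich~\cite{FKS}, Chen and Rizzi~\cite{CR} showed that each closed flat $3$-manifold is the only cusp type of a hyperbolic $4$-manifold, which is even cusp transitive. They start from a cusped piece whose boundary is compact and made of totally geodesic facets. The piece is assembled from special Coxeter polytopes, of which no example is known for $n\ge5$.

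In high dimension one has to start from arithmetic manifolds, and this raises two obstacles. For $n\ge5$, a cusped arithmetic $n$-manifold has no closed totally geodesic hypersurface, by Meyer's theorem. Moreover, McCoy and Sell~\cite{MS} found pairs of flat manifolds that never occur as cusp types in the same arithmetic commensurability class. We show that both obstacles disappear among general hyperbolic manifolds.

A flat metric is \emph{rational} if its translation lattice has rational Gram matrix. On any closed flat manifold such metrics are dense.

\begin{thm}\label{thm:sets}
Let $n\ge4$ and let $\mathcal N$ be a finite set of closed flat $(n-1)$-manifolds with rational metrics. There is a connected, complete, finite-volume hyperbolic $n$-manifold with non-empty compact totally geodesic boundary whose set of cusp sections, up to similarity, is exactly $\mathcal N$.
\end{thm}

Doubling gives a manifold without boundary with the same set of cusp sections. Hence there is no restriction at all on the set of cusp types of a hyperbolic manifold. The theorem rests on the following result.

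\begin{thm}\label{thm:brooks}
Let $n\ge3$, let $q$ be an isotropic rational quadratic form of signature $(n,1)$, and let $\Lambda<\mathrm O^+(q,\Z)$ be a geometrically finite group whose cusps, if any, have rank $n-1$. There are a finite-index subgroup $\Lambda'<\Lambda$ and a finite-volume hyperbolic $n$-manifold $M$, with holonomy in $\mathrm O^+(q,\Q)$, such that $M$ contains one or more disjoint copies of the convex core of $\HH^n/\Lambda'$ and every cusp of $M$ belongs to one of them.
\end{thm}

\begin{cor}
Every convex cocompact subgroup of $\mathrm O^+(q,\Z)$ is virtually contained in a cocompact lattice with rational entries. In particular, a closed hyperbolic surface or $3$-manifold defined by a rational quadratic form has a finite cover that embeds totally geodesically in a closed hyperbolic manifold of any given larger dimension.
\end{cor}

For $n\ge4$ these lattices cannot be arithmetic. The corollary may be compared with the theorem of Brooks~\cite{Br} in dimension $3$, where the group is deformed instead of being replaced by a finite-index subgroup.

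Here is the idea of the proof. We build a hyperbolic manifold $U$ with one large toral cusp and a small compact boundary, which we call a \emph{cage}. A packing result provides arithmetic manifolds in which every cusp lies in a cover of $U$, so that the complement of the cages is compact. Rational homotheties commensurate the lattice, so this can be done at two very different scales. The boundary of $U$ then virtually bounds two compact manifolds, one small and one large. We pack the small one inside the large one, remove it, and glue the inner boundary to the outer one. The caged cusps disappear.

The packing is proved by gluing along a hierarchy, as in Agol's proof of the virtual Haken conjecture~\cite{A}, and relies on the work of Wise~\cite{W} and Haglund--Wise~\cite{HW}. Theorem~\ref{thm:sets} also uses the hybrid construction of Gromov and Piatetski-Shapiro~\cite{GPS}.

Our method does not control the number of cusps, and it does not make the manifolds symmetric. So we do not answer the following.

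\begin{quest}
Can the manifold of Theorem~\ref{thm:sets} be chosen with exactly one cusp for each element of $\mathcal N$?
\end{quest}

A positive answer would give cusp-transitive manifolds with every cusp type in every dimension.

In Section~\ref{sec:prel} we fix the notation and recall some results. In Section~\ref{sec:walls} we find closed hypersurfaces in cusped arithmetic manifolds, and in Section~\ref{sec:cube} we study their dual cube complex. Section~\ref{sec:pack} contains the packing result. We prove Theorem~\ref{thm:brooks} in Section~\ref{sec:remove} and Theorem~\ref{thm:sets} in Section~\ref{sec:geod}.

\section{Preliminaries}\label{sec:prel}

Let $q$ be an isotropic rational form of signature $(n,1)$, with $n\ge3$, and set $d=n-1$. The group $\G=\mathrm O^+(q,\Q)$ is dense in $\mathrm{Isom}(\HH^n)$. It acts transitively on the rational ideal points, which we call \emph{cusp points}. We identify $\HH^n$ with $\R^d\times(0,\infty)$, using linear coordinates in which $\G$ contains all rational translations and positive rational homotheties.

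An \emph{arithmetic lattice} will be a torsion-free subgroup $\Gamma<\G$ commensurable with $\mathrm O^+(q,\Z)$. Its parabolic fixed points are the cusp points. A \emph{thick part} $\T\subset\HH^n$ is the complement of a $\Gamma$-invariant family of disjoint open horoballs $B_c$, one for each cusp point $c$. The \emph{shadow at $c$} of a set is its projection to $\partial B_c$ along the geodesics ending at $c$. We write $N_r(\cdot)$ for closed $r$-neighbourhoods, and $\Gamma_x$ for the stabilizer of an object $x$.

Suppose that two disjoint closed co-oriented hypersurfaces of a complete, possibly disconnected, hyperbolic manifold have isometric neighbourhoods. Cutting along both and regluing crosswise gives another complete hyperbolic manifold. We call this operation \emph{switching}. The hypersurfaces need not be totally geodesic.

A subgroup of a Kleinian group is \emph{admissible} if it is normal, has finite index, and contains all the parabolic elements. The corresponding cover is trivial over the cusps. For an abstract hyperbolic group we drop the last condition. A property holds for \emph{deep} subgroups if it holds for all the admissible subgroups contained in some fixed admissible subgroup.

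\begin{thm}[\cite{A,HW,W}]\label{thm:AW}
The fundamental group of a compact non-positively curved cube complex is virtually compact special as soon as it is hyperbolic. Let $\Pi$ be a torsion-free, hyperbolic, virtually compact special group. Then:
\begin{enumerate}
\item quasiconvex subgroups of $\Pi$ are separable;
\item if $\Pi_1,\dots,\Pi_s$ is a malnormal collection of quasiconvex subgroups, then for all deep $\Pi_i'<\Pi_i$ there is a finite-index normal subgroup $\Pi'<\Pi$ with $\Pi'\cap\Pi_i=\Pi_i'$ for each $i$.
\end{enumerate}
\end{thm}

Part (2) is the usual consequence of Wise's malnormal special quotient theorem.

\begin{thm}[\cite{BHW,MM}]\label{thm:sep}
In an arithmetic lattice, geometrically finite subgroups are separable, and so are products of two of them.
\end{thm}

\section{Walls}\label{sec:walls}

In this section we construct closed immersed hypersurfaces without parabolics. For $n=3$ much stronger results are known~\cite{CF,KW}.

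\begin{defn}
A \emph{wall} is a connected, properly embedded smooth hypersurface $W\subset\HH^n$ such that each of its two sides contains a half-space, and some convex cocompact subgroup of an arithmetic lattice acts cocompactly on $W$.
\end{defn}

A wall is quasiconvex, so each of its sides is at bounded distance from its own convex hull. For every arithmetic lattice $\Gamma$, the group $\Gamma_W$ is convex cocompact and cocompact on $W$, and the family $\Gamma W$ is locally finite and stays at bounded distance from $\T$.

\begin{lemma}\label{lem:union}
For every $K$ there are $R_0$ and $D$ with the following property. Let $\mathcal A$ be a locally finite family of hyperplanes. Assume that each ball of radius $R_0$ either meets at most $K$ of them, or meets only hyperplanes with a common ideal point. Then each component of $N_1(\bigcup\mathcal A)$ is $D$-quasiconvex.
\end{lemma}

\begin{proof}
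Take a shortest path in the component between two given points, and a subpath $\alpha$ of length at most $R_0-1$. We claim that the length of $\alpha$ exceeds the distance between its ends by at most a constant depending only on $K$. For $R_0$ large the whole path is then a uniform quasigeodesic~\cite{CDP}, which proves the lemma.

Suppose first that the hyperplanes near $\alpha$ share the point $\infty$. From each end of $\alpha$ move to a hyperplane, then go up vertically until the two rays are within distance $1$. This gives a competitor of the required length.

Otherwise, since $\alpha$ meets each convex set $N_1(H)$ in a geodesic segment, it is a concatenation of at most $K$ segments, each lying in some $N_1(H)$. Approximate these segments by a tree. If the excess of length is large, two of them have long subsegments at bounded distance from each other. Near their midpoints these subsegments are within $1/4$ of each other, and the first one is within $1/4$ of its hyperplane. This yields a shortcut, a contradiction.
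\end{proof}

\begin{prop}\label{prop:wall}
Walls exist.
\end{prop}

\begin{proof}
Fix an arithmetic lattice $\Gamma<\mathrm O^+(q,\Z)$, and finitely many $\Gamma$-orbits of rational hyperplanes that pass through each cusp point in $d$ independent directions. Choose $\T$ so that $B_c$ meets only those passing through $c$. Let $s=(n+1)^2$ and $K=2s$, take $R_0$ and $D$ from Lemma~\ref{lem:union}, and fix a large $R\ge R_0$.

For a large prime $\ell$, the congruence subgroup $\Gamma(\ell)$ has index at most $\ell^s$. Select each $\Gamma(\ell)$-orbit of our hyperplanes independently with probability $\ell^{-1/2}$, and let $\mathcal A$ be the resulting family.

At a cusp point $c$, each of the $d$ directions contains at least $\ell/2$ different orbits, because the normal vectors of the translates of a hyperplane contain an arithmetic progression. The probability that none is selected is at most $e^{-\sqrt\ell/2}$. A ball of radius $R$ meeting $\T$ lies in a $\Gamma$-translate of a fixed compact set. This set meets boundedly many hyperplanes, which lie in distinct $\Gamma(\ell)$-orbits, and the probability that more than $K$ are selected is $O(\ell^{-s-1/2})$. Up to $\Gamma(\ell)$ there are $O(\ell^s)$ events of both kinds. So we can choose $\mathcal A$ that cuts every horosphere $\partial B_c$ into bounded pieces, and has at most $K$ members in each such ball.

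Let $Z$ be a component of $N_1(\bigcup\mathcal A)$. It is $D$-quasiconvex by Lemma~\ref{lem:union}. If its limit set were the whole sphere, it would be $(D+1)$-dense, which is impossible for $K$ hyperplanes in a large ball. Hence $Z$ misses a half-space. Let $Q$ be the closed chamber of the hyperplanes of $Z$ that contains this half-space. Its boundary is quasiconvex, since a geodesic with ends in $\partial Q$ stays in $Q$ and near $Z$.

Remove from $Q$ the horoballs $B_c$ centred on hyperplanes of $Z$, and call the result $Q^\circ$. At each such $c$ the shadow of $Q$ is a polytope of bounded diameter. So $\partial Q^\circ$ is still quasiconvex. By local finiteness, the stabilizer of $Z$ and $Q$ in $\Gamma(\ell)$ acts cocompactly on $\partial Q^\circ$, and is therefore convex cocompact. Both $Q^\circ$ and its complement contain half-spaces. It remains to smooth $\partial Q^\circ$ equivariantly, and to join its components by finitely many orbits of thin tubes.
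\end{proof}

\section{The cube complex}\label{sec:cube}

In this section we use the walls to cubulate $\Gamma$ relative to its cusps, following~\cite{BW,EG}. This lets us apply Theorem~\ref{thm:AW} to covers that are trivial over the cusps.

A \emph{wall system} for $\Gamma$ is a union of finitely many $\Gamma$-orbits of walls such that any two ideal points are interior to half-spaces lying on opposite sides of one of the walls. Every geodesic has a $\Gamma$-translate meeting a fixed compact set, and $\G$ is dense. So, by Proposition~\ref{prop:wall} and compactness, every finite set of walls is contained in a wall system.

Fix a wall system and let $\CC$ be its dual CAT(0) cube complex~\cite{S}. The hyperplanes of $\CC$ correspond to the walls. Each cusp point $c$ determines a vertex $v_c$, given by the sides that contain a horoball at $c$.

\begin{lemma}
The action of $\Gamma$ on $\CC$ is cocompact. The stabilizer of $v_c$ is $\Gamma_c$, and all other points have trivial stabilizer. The complex $\CC$ is Gromov hyperbolic.
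\end{lemma}

\begin{proof}
Pairwise crossing walls are uniformly quasiconvex and pairwise intersect, so they all pass near a common point, which is near $\T$. Hence there are finitely many orbits of maximal cubes~\cite{S,HrW2}. A loxodromic element has unbounded orbits, because some wall separates its fixed points. Edge stabilizers lie in wall stabilizers, which have no parabolics, so they are trivial. A parabolic element of $\Gamma_c$ fixes $v_c$, and it fixes no other point, since otherwise one of its powers would fix an edge. Finally, $\CC$ is quasi-isometric to the Cayley graph of $\Gamma$ with the cusp groups coned off~\cite[Theorem~5.1]{CC}.
\end{proof}

The link of $v_c$ is locally finite, and $\Gamma_c$ acts on it freely and cocompactly. We call $\Gamma$ \emph{wide} if, for all $c$, every non-trivial element of $\Gamma_c$ moves every point of this link by more than $4\pi$. Only finitely many conjugacy classes can violate this condition.

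In the next lemma we allow subcomplexes of the cubical subdivision of $\CC$.

\begin{lemma}\label{lem:command}
Let $\Gamma$ be wide, and let $\Delta<\Gamma$ act cocompactly on a convex subcomplex $\DD\subset\CC$.
\begin{enumerate}
\item The complex $\DD/\Delta$ is non-positively curved. Its fundamental group is the quotient of $\Delta$ by the subgroup generated by the parabolics, and it is hyperbolic.
\item Consider finitely many $\Delta$-orbits of convex subcomplexes of $\DD$, represented by $\DD_1,\dots,\DD_s$, whose stabilizers $\Delta_i$ act cocompactly on them. Assume that no two of these subcomplexes share an edge, or contain edges at distance at most $4\pi$ in a link, or are preserved by a common loxodromic. Then for all deep $\Delta_i'<\Delta_i$ there is an admissible $\Delta'<\Delta$ with $\Delta'\cap\Delta_i=\Delta_i'$ for each $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The links of $\DD/\Delta$ are flag because $\Gamma$ is wide, and its fundamental group is $\Delta$ modulo the elements with fixed points. A local isometry from a flat plane or a flat strip to $\DD/\Delta$ lifts to $\DD$. Indeed, the projection branches only at the vertices $v_c$, and there a loop of length $2\pi$ in the link lifts to a loop. Since $\CC$ is hyperbolic, there are no flat planes, and (1) follows from the flat plane theorem~\cite{BH}.

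The maps $\DD_i/\Delta_i\to\DD/\Delta$ are local isometries, so they give quasiconvex subgroups. By Theorem~\ref{thm:AW}, it suffices to prove that these form a malnormal collection. If not, two distinct elevations to the universal cover are joined by a periodic flat strip, which has positive width as they share no edge. Lift the strip to $\DD$. By the condition on links, each of its boundary lines lies in a single subcomplex of our family. The loxodromic that translates the strip preserves both subcomplexes, so they coincide, and contain the strip by convexity. Then the two elevations coincide too, a contradiction.
\end{proof}

\begin{defn}
An arithmetic lattice $\Gamma$ with a wall system is \emph{good} if it is wide, $\CC/\Gamma$ is special, and no loxodromic preserves two distinct walls of the same orbit. The orbits of walls are called \emph{colours}, and are numbered $1,\dots,k$.
\end{defn}

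For a good lattice, distinct hyperplanes of $\CC$ of the same colour are disjoint. Moreover, by cocompactness and local finiteness, distinct walls of the same colour have \emph{bounded overlap}: the projection of the convex hull of one to the convex hull of the other has uniformly bounded diameter.

\begin{lemma}\label{lem:good}
Let $\Gamma$ be an arithmetic lattice with a wall system, and let $N$ be one of its cusp sections. Then $\Gamma$ has a good finite-index subgroup with a cusp section similar to $N$.
\end{lemma}

\begin{proof}
Let $P<\Gamma$ be the group of $N$, with translation lattice $L$ of index $b$. Let $\ell\equiv1\pmod b$ be a large prime. By~\cite{ES}, $P$ contains a conjugate $P_\ell$ of itself under a homothety of ratio $\ell$. We have $P\cap\Gamma(\ell)=\ell L$, so $\Gamma'=P_\ell\,\Gamma(\ell)$ has $P_\ell$ as a cusp group. The $b$-th power of every element of $\Gamma'$ lies in $\Gamma(\ell)$. Hence $\Gamma'$ is wide for large $\ell$.

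By Lemma~\ref{lem:command}, Theorem~\ref{thm:AW} and~\cite[Theorem~9.3]{HrW1}, the complex $\CC/\Gamma'$ has a finite special cover in which each hyperplane group is malnormal. It corresponds to a subgroup of $\Gamma'$ with the same cusp groups. A loxodromic preserving two hyperplanes of the same orbit would give a periodic flat strip between them. Projecting the strip to the quotient would contradict malnormality.
\end{proof}

Replace a small cone neighbourhood of each $v_c$, equivariantly, by the mapping cylinder of a $\Gamma_c$-equivariant map from the link to $\partial B_c$. We get a contractible polyhedron $X$ on which $\Gamma$ acts freely, properly and cocompactly. Thus the covers of $X/\Gamma$ correspond to those of $\HH^n/\Gamma$. Fix equivariant maps $\alpha\colon\HH^n\to X$ and $\beta\colon X\to\HH^n$.

Cutting $X$ along any family of hyperplanes leaves contractible pieces. Cutting along all of them leaves one \emph{cell} for each vertex of $\CC$. The cell of $v_c$ is a \emph{cusp cell}, and the others are \emph{ordinary}.

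\section{Packing}\label{sec:pack}

In this section $\Gamma$ is a good lattice with a fixed thick part. We show that a family of sufficiently small geometrically finite pieces virtually embeds in a cover of $\HH^n/\Gamma$ that has no further cusps.

\subsection{Patterns}

\begin{defn}
A \emph{$D$-pattern} is a pair $(\Lambda,Y)$, where $\Lambda<\Gamma$ acts cocompactly on a closed connected set $Y\subset N_D(\T)$, and:
\begin{itemize}
\item the part of the convex hull of $Y$ lying in $\T$ is contained in $N_D(Y)$;
\item each $\Lambda_c$ is trivial or has finite index in $\Gamma_c$.
\end{itemize}
The \emph{cusps} of the pattern are the flat manifolds $\partial B_c/\Lambda_c$, one for each $\Lambda$-orbit of points $c$ with $\Lambda_c\ne1$.
\end{defn}

Any point of the hull at bounded distance from $\T$ is also at bounded distance from $Y$, as one sees by descending along a geodesic with ends in $Y$. If $\Lambda_c=1$, the shadow of $Y$ at $c$ is bounded; let $\delta_c$ be its diameter. We set
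\[
|Y|=\operatorname{vol}\bigl(N_1(Y)/\Lambda\bigr),\qquad \|Y\|=|Y|+\sum\delta_c^{\,d},
\]
where the sum is over the finitely many $\Lambda$-orbits with $\Lambda_c=1$ and $\delta_c\ge1$.

The next lemma is a quantitative version of the ping-pong argument of Gitik~\cite{Gi}.

\begin{lemma}\label{lem:attach}
For every $D$ there is $D'$ such that, given a colour $j$, each $D$-pattern $(\Lambda,Y)$ is contained in a $D'$-pattern $(\Lambda',Y')$ with these properties:
\begin{enumerate}
\item $Y'$ is the union of the $\Lambda'$-translates of $Y$ and of the walls of colour $j$ meeting $Y$;
\item $gY\cap Y=\emptyset$ for $g\in\Lambda'\setminus\Lambda$;
\item $|Y'|\le D'|Y|$;
\item the two patterns have the same cusps, and for each $c$ there is $g\in\Lambda'$ such that the shadow of $Y'$ at $c$ is within $D'$ of that of $gY$; if $\Lambda_c\neq1$, we can take $g=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
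All bounds in this proof are independent of the $D$-pattern. Let $C$ be the convex hull of $Y$. For a wall $W$ of colour $j$ meeting $Y$, let $C_W$ be its hull, and let $E_W$ be the projection of $C$ to $C_W$. The set $E_W$ is uniformly quasiconvex, and it is at bounded distance from $C$, hence from $Y$. Each point is near boundedly many walls. So the volumes of the sets $N_1(E_W)/\Lambda_W$, summed over the $\Lambda$-orbits of such walls, add up to $O(|Y|)$.

Fix a large $R$, depending on $D$. The group $\Gamma_W$ acts freely on the hyperplane of $\CC$ dual to $W$, with compact special quotient, and this hyperplane is equivariantly quasi-isometric to $C_W$. There, $N_R(E_W)$ corresponds to a quasiconvex set, whose cubical convex hull is at bounded distance from it~\cite{H}. The quotient of this hull by $\Lambda_W$ embeds in its canonical completion~\cite{HW}, a cover whose degree is its number of vertices. We obtain a subgroup $F_W$ with $\Lambda_W<F_W<\Gamma_W$, of index $O(\operatorname{vol}(N_1(E_W)/\Lambda_W))$, such that
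\[
\operatorname{dist}(E_W,fE_W)\ge R\qquad\text{for all } f\in F_W\setminus\Lambda_W .
\]

Let $\Lambda'$ be the amalgam of $\Lambda$ with the groups $F_W$ along the $\Lambda_W$, one for each orbit. It maps to $\Gamma$, and we define $Y'$ by (1). Then (3) holds.

A reduced path in the Bass--Serre tree gives a chain in which translates of $C$ alternate with hulls of walls. Join two points of its extreme members by a broken geodesic, which crosses each intermediate wall hull along a shortest segment between the projections of its two neighbours. Such a segment has length at least $R$, and it has bounded Gromov product with the adjacent segments, which lie near translates of $C$. If an adjacent segment is short, bounded overlap controls the Gromov product with the next wall segment. So for large $R$ the broken geodesic is a uniform quasigeodesic. It follows that $\Lambda'$ injects in $\Gamma$, that (2) holds, and that the hull of $Y'$ is at bounded distance from the translates of $C$ and of the $C_W$.

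For (4), put $c=\infty$. Hulls of walls have bounded height. A geodesic joining two different translates of $C$ passes near such a hull, so at most one translate $gC$ rises above a certain fixed height. If two points of $Y'$ have distant shadows, the geodesic between them rises high, so it crosses a suitable fixed level near $gC$, and hence near $gY$. Thus both shadows are near that of $gY$. If no translate is high, the shadow of $Y'$ has bounded diameter. Finally, the uniqueness of the high translate shows that $\Lambda'_c=(g\Lambda g^{-1})_c$, and that distinct cusps of $\Lambda$ remain distinct.
\end{proof}

\begin{rem}\label{rem:attach}
Specialness was used only for (3). The other conclusions hold in any arithmetic lattice, for any $\Lambda$-invariant set of walls meeting $Y$ and belonging to an orbit with bounded overlap. The groups $F_W$ are then given by Theorem~\ref{thm:sep}. They can be taken inside any finite-index subgroup containing $\Lambda$, with no change in $D'$.
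\end{rem}

Given a pattern $(\Lambda,Y)$ with hull $C$, let $\CC(Y)\subset\CC$ be the convex subcomplex spanned by the vertices that lie on the side of $C$ for every wall disjoint from $C$.

\begin{lemma}\label{lem:hull}
The group $\Lambda$ acts cocompactly on $\CC(Y)$. The map $\beta$ sends the midpoints of the edges of $\CC(Y)$ to within a distance from $Y$ that depends only on $D$.
\end{lemma}

\begin{proof}
The walls of a maximal cube of $\CC(Y)$ meet $C$ and one another. So they all pass near a point $x\in C$, which is therefore near $Y$. Consider a wall separating the cube from the vertex determined by $x$. By maximality it does not cross some wall of the cube, so it separates that wall from $x$, and it passes near $x$ as well. Hence the cube is determined by $x$ up to boundedly many choices, and both claims follow by cocompactness.
\end{proof}

Goodness plays no role in this lemma. In particular, Theorem~\ref{thm:AW} applies to all convex cocompact subgroups of arithmetic lattices.

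\subsection{The packing theorem}

\begin{thm}\label{thm:pack}
There is a function $K(D)$ with the following property. Let $(\Lambda_i,Y_i)$ be finitely many $D_i$-patterns with positive rational weights $w_i$. Assume that for some numbers $t$ and $\rho$:
\begin{itemize}
\item[(P1)] the cusps of the patterns, counted with weights, cover each cusp section of $\HH^n/\Gamma$ with total degree $t$;
\item[(P2)] $\sum_i w_iK(D_i)\,\|Y_i\|\le t$;
\item[(P3)] $\rho$ is larger than every $K(D_i)$ and every $\delta_c$; moreover, over each cusp of $\HH^n/\Gamma$, at least half of the weighted volume of the cusps of the patterns consists of points whose $4\rho$-ball is embedded and misses the shadow of the pattern owning the cusp.
\end{itemize}
Then for some $e$ there is a possibly disconnected cover $M\to\HH^n/\Gamma$ of degree $et$ in which degree-$ew_i$ covers of the sets $N_{D_i}(Y_i)/\Lambda_i$ embed disjointly. These covers are trivial over the cusps, and their cusps are exactly the cusps of $M$. No loxodromic in the group of a component of $M$ preserves two distinct lifts of these sets.

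Furthermore, given deep subgroups $\Lambda_i'<\Lambda_i$, each component of $M$ has an admissible cover in which all the elevations of these sets have groups $\Lambda_i'$.
\end{thm}

\begin{proof}
\emph{Enlarging the patterns.} We omit the index $i$. Set $\Lambda^0=\Lambda$. Let $A^0\subset X$ be a connected $\Lambda$-invariant subpolyhedron, at bounded distance from $\alpha(Y)$, which contains $\alpha(N_D(Y))$ and meets the cusp cells with $\Lambda_c\ne1$. For $j=1,\dots,k$ in turn, thicken the current pattern by a bounded amount and apply Lemma~\ref{lem:attach} with the colour $j$, obtaining a group $\Lambda^j$. Let $A^j$ be the union of the $\Lambda^j$-translates of $A^{j-1}$ and of the hyperplanes of colour $j$ that meet it.

We choose each thickening so that it contains $\beta(A^{j-1})$ and meets the walls of these hyperplanes. Then $A^j/\Lambda^j$ is compact and contains $A^{j-1}/\Lambda^{j-1}$. Also, \emph{every hyperplane of colour $j$ that meets $A^j$ is contained in it}.

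Let $X_j$ be $X/\Gamma$ cut along the colours $1,\dots,j$. We prove the following by descending induction on $j$.
\begin{itemize}
\item[$(*_j)$] For some $e$ there is a cover $Z_j\to X_j$ of degree $et$. It contains disjoint embedded covers of degree $ew_i$ of the spaces $A_i^j/\Lambda_i^j$, cut along the colours $1,\dots,j$. Its cusp cells are copies of those of the cusps of the patterns, each with its own part of the pattern.
\end{itemize}

\emph{The case $j=k$.} Choose $e$ to clear denominators. For each cusp of the $i$-th pattern, take $ew_i$ copies of the corresponding cusp cell modulo $(\Lambda_i)_c$. Take also $et$ copies of each ordinary cell of $X/\Gamma$. By (P1) we get a cover $Z_k$ of degree $et$.

Cutting $A_i^k/\Lambda_i^k$ along all colours gives one piece for each orbit of cells meeting $A_i^k$. We have to place $ew_i$ copies of each piece. The pieces in cells with non-trivial stabilizer are already in place. There are $O(|Y_i|)$ pieces in all, so by (P2) each ordinary piece can be given a cell of its own.

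Each remaining piece lies in a cusp cell, over a Euclidean ball. By Lemma~\ref{lem:attach}(4), the radii are at most $\delta_c+O(1)$, and the balls have total volume $O(\|Y_i\|)$. Deck transformations move a ball to within a bounded distance of any point of any cusp lying over the same cusp of $\HH^n/\Gamma$; we enlarge the radii by this amount. Now place the balls in order of decreasing radius, with centres in the set described in (P3), and outside the doubles of the earlier balls. If $K$ is large enough, (P2) ensures that there is always room. The balls are then embedded and disjoint, and they miss the pieces already in place.

\emph{From $j$ to $j-1$.} Call \emph{faces} the components of the part of $Z_j$ lying over the two sides of the hyperplane of colour $j$. A face is either contained in the embedded sets or disjoint from them. In the first case, we regard it as a cover of a component of a hyperplane of some $A_i^j/\Lambda_i^j$, cut along the lower colours. In the second case, we regard it as a cover of a component of the hyperplane of $X/\Gamma$, cut along the lower colours. We call this component the \emph{base} of the face.

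Over each base, the faces on the two sides have the same total degree. In the first case both degrees equal $ew_i$, and the second case follows by subtraction from $et$.

Each component of $Z_j$ corresponds to a quotient $\DD/\Delta$, and its faces satisfy the assumptions of Lemma~\ref{lem:command}(2), because $\Gamma$ is good. Choose for every base a regular cover that is deep for all the faces over it. By that lemma, each component of $Z_j$ has a finite cover, trivial over the cusp cells, in which all faces are the chosen covers. Take enough copies to make the degree the same over all components. Now over each base there are equally many faces on the two sides, and they are isomorphic as covers of the base. Glue them in pairs. We obtain a cover $Z_{j-1}$ of $X_{j-1}$, which contains covers of the $A_i^j/\Lambda_i^j$ cut along the colours below $j$. Restricting to $A_i^{j-1}/\Lambda_i^{j-1}$ gives $(*_{j-1})$.

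\emph{Conclusion.} The cover $Z_0$ determines $M$, and the sets $N_{D_i}(Y_i)$ embed as claimed because $\alpha$ maps them into the $A_i^0$. We may run the argument with each $D_i$ replaced by a larger constant depending on it. Then, by Lemma~\ref{lem:hull}, the subcomplexes $\CC(Y)$ of two distinct lifts have no equal or nearby edges. Two lifts are not preserved by a common loxodromic, since its axis would meet $\T$ near both. The last claim now follows from Lemma~\ref{lem:command}(2).
\end{proof}

\section{Removing cusps}\label{sec:remove}

In this section we prove the following statement. Together with Lemma~\ref{lem:good}, it implies Theorem~\ref{thm:brooks}.

\begin{thm}\label{thm:main}
Let $\Gamma$ be good, and let $\Lambda<\Gamma$ be geometrically finite with all cusps of rank $d$. Let $V\subset\HH^n/\Lambda$ be the union of a compact set and of horoball neighbourhoods of the cusps. For every deep $\Lambda'<\Lambda$ there is a finite-volume hyperbolic manifold, with holonomy in $\G$, that contains one or more disjoint copies of the preimage of $V$ in $\HH^n/\Lambda'$ and has no cusps outside them.
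\end{thm}

\subsection{The cage}

Choose $g_1,\dots,g_h\in\G$ sending $\infty$ to representatives of the cusps of $\Gamma$, and use them as coordinates at those cusps. Fix an integer $w\geq1$ with this property: if two edges at the vertex $v_{g_i\infty}$ are at distance at most $4\pi$ in its link, then the shadows of their walls together have diameter less than $w$ in the sup norm.

Choose a wall $W$ whose \emph{inner side}, the one not containing a horoball at $\infty$, contains $[-1,1]^d\times(0,1]$. The walls $g_i(W+z)$, for $z\in\Z^d$, lie in finitely many $\Gamma$-orbits. We choose $\T$ so that each horoball $B_c$ lies on one side of every wall in these orbits and misses the hull of the other side. We also require that, in the coordinates at any cusp, the other horoballs lie below height $1$.

Enlarge $V$ so that its preimage in $\HH^n$ is the union of a pattern $Y$ and of the horoballs $B_c$ with $\Lambda_c\ne1$, with $\partial B_c\subset Y$ for these $c$.

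The construction has two integer parameters $\lambda\geq2$ and $m$. We will fix $\lambda$ first and then take $m$ large. Constants in $O_\lambda(\cdot)$ may depend on $\lambda$ but not on $m$. Constants in $O(\cdot)$ depend on neither. We also write $\lambda$ for the homothety of ratio $\lambda$.

By Lemma~\ref{lem:good}, there is a lattice $\Gamma_1$, good for a wall system containing all the $W+z$, such that $g\Gamma_1g^{-1}<\Gamma$ for each $g$ among the $2h$ isometries $g_i$ and $g_i\lambda$. Let $H_s$ be the horoball above height $s$. Choose $\tau$ so large that, for all such $g$ and $g'$, the horoball $gH_{\tau-1}$ misses all $\Gamma$-translates of $Y$, of the $g'$-images of the walls of $\Gamma_1$, and of $g'H_1$, except for horoballs with its own centre.

Let $m$ be such that $m\Z^d<\Gamma_1$. The \emph{grid} $L\subset\R^d$ is the set of points with some coordinate within $w$ of $m\Z$. The closures of its complementary components are called \emph{boxes}. The \emph{grid walls} are the $W+z$ with $z\in L\cap\Z^d$. Their inner sides cover $L\times(0,1]$.

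The pair $(m\Z^d,\,L\times[1,\tau])$ is an $O_\lambda(1)$-pattern for $\Gamma_1$, and it meets all the grid walls. Apply Lemma~\ref{lem:attach} once for each colour. We get an $O_\lambda(1)$-pattern $(\Theta,Z)$ such that:
\begin{itemize}
\item $Z$ contains $L\times[1,\tau]$ and all the grid walls;
\item its only cusp is $\R^d/m\Z^d$, where its shadow is within $O_\lambda(1)$ of $L$;
\item its other shadows have diameter $O_\lambda(1)$, and $\|Z\|=O_\lambda(m^{d-1})$.
\end{itemize}
The images $g_iZ$ and $g_i\lambda Z$ are patterns for $\Gamma$ with the same bounds.

\begin{defn}
The \emph{cage} $U\subset\HH^n/\Theta$ is a thin closed neighbourhood, with smooth compact boundary, of the image of $Z\cup H_\tau$.
\end{defn}

\subsection{The small filling}

The cusp of $g_iZ$ covers the $i$-th cusp of $\Gamma$ with degree $a_im^d$, where $a_i$ is a fixed rational number. Give $g_iZ$ the weight $1/a_i$. For large $m$, the conditions (P1)--(P3) hold with $t=m^d$ and $\rho=O_\lambda(1)$. Theorem~\ref{thm:pack} gives a cover $M_1$ of degree $e_1m^d$. By the choice of $\tau$, it contains disjoint covers of $U$, of total degree $e_1\sum 1/a_i$, and these contain all its cusps. Let $Q$ be the closure of their complement. It is a compact manifold.

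We now enclose $Q$ in patterns, with bounds independent of $\lambda$. Work in the universal cover of a component of $M_1$, where each cusp point $c$ has its own grid, boxes and grid walls. A \emph{label} $\omega$ is a choice of a side of each grid wall, together with a choice of a box at each $c$ for which only outer sides were chosen.

A point outside the cages has a label: if it is on the outer side of all the grid walls of $c$, then its shadow at $c$ is not in the grid. This label is locally constant. Let $C_\omega$ be the intersection of the closed convex hulls of the chosen sides and of the vertical prisms over the chosen boxes. It is a convex set containing all points with label $\omega$. Let $\Delta_\omega$ be the stabilizer of $\omega$ in the group of the component, and let $Y_\omega=C_\omega\cap\T$. We ignore labels with $C_\omega=\emptyset$.

\begin{lemma}\label{lem:label}
Each $(\Delta_\omega,Y_\omega)$ is a $1$-pattern without cusps, whose shadows have diameter $O(m)$. The retraction of $\HH^n$ onto $\T$ sends $C_\omega$ to $Y_\omega$. The sum of the $\|Y_\omega\|$ over all orbits of labels is $O(e_1m^d)$. Finally, given a finite-index subgroup of each $\Delta_\omega$, one for each orbit, the group of the component has an admissible subgroup that meets $\Delta_\omega$ inside it.
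\end{lemma}

\begin{proof}
We claim that a unit ball centred in $N_1(\T)$ meets $O(1)$ of the sets $C_\omega$. All grid walls belong to a fixed locally finite family, so only $O(1)$ of them are near the ball. For the others the side is determined by the ball. The ball is near $O(1)$ horoballs, and at each of these its shadow meets at most $2^d$ boxes. At the other cusp points its shadow is small and meets at most one box. This proves the claim. Hence $\Delta_\omega$ is cocompact on $Y_\omega$, and $\sum|Y_\omega|=O(\operatorname{vol}M_1)=O(e_1m^d)$.

Suppose that $C_\omega$ meets $B_c$. By the choice of $\T$, all the chosen sides contain $B_c$. Suppose that a box is chosen at $c'\ne c$. In the coordinates at $c'$, the horoball $B_c$ lies below height $1$ and outside the inner sides, so its shadow misses the grid and lies in that box. Therefore $C_\omega\cap B_c$ is the whole part of $B_c$ over one box, and this box determines $\omega$. This proves the claim on the retraction, and shows that $Y_\omega$ is connected. If instead $C_\omega$ misses $B_c$, its shadow at $c$ has bounded diameter by convexity. Each cusp of $M_1$ has a single box, so the boxes contribute $O(e_1m^d)$ to $\sum\|Y_\omega\|$.

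A non-trivial element of a cusp group of $M_1$ moves the shadow of $C_\omega$ to a set at distance at least $2w$ from it. By the choice of $w$, the complex $\CC(Y_\omega)/\Delta_\omega$ maps by a local isometry to the cube complex of the component. The last statement follows from Lemma~\ref{lem:command}(1) and Theorem~\ref{thm:AW}(1).
\end{proof}

\subsection{The large filling}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:pack} to three kinds of patterns:
\begin{itemize}
\item $(\Lambda,Y)$, with weight $1$;
\item the $(\Delta_\omega,Y_\omega)$, one for each orbit, with weight $1/e_1$;
\item the $g_i\lambda Z$, with weight $w_i=(t-b_i)/(a_i\lambda^dm^d)$.
\end{itemize}
Here $b_i$ is the total degree of the cusps of $\Lambda$ over the $i$-th cusp of $\Gamma$, so that (P1) holds. The number $t$ is determined by the equation
\begin{equation}\label{eq:balance}
\sum w_i=\sum 1/a_i ,
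\end{equation}
which gives $t=\lambda^dm^d+O(1)$.

By Lemma~\ref{lem:label}, the left-hand side of (P2) is $O(m^d)+O_\lambda(m^{d-1})$. For (P3) we can take $\rho=O(m)$ when $m$ is large, while the boxes of $g_i\lambda Z$ have side about $\lambda m$. So we can fix $\lambda$, and then $m$, in such a way that both conditions hold. We get a cover $M_2$ of degree $e_2t$.

The manifold $M_2$ contains covers of $V$ of degree $e_2$, covers of $Q$ of degree $e_2/e_1$, and covers of $U$ of degree $e_2\sum w_i$. Let us check that they are embedded and disjoint. For the covers of $Q$ among themselves, this follows by retracting onto $\T$. The pieces of $Q$ are within $O_\lambda(1)$ of the $Y_\omega$, so they miss the other patterns, provided we declare the constants $D=O_\lambda(1)$ of those patterns to be large enough. They stay below height $\tau$, whereas the horoballs of the new cages start at height $\lambda\tau$. The other patterns miss those horoballs by the choice of $\tau$. Nothing else enters the cusps of $V$, since $Y$ contains their horospheres.

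By \eqref{eq:balance}, the boundary of the covers of $Q$ and the boundary of the covers of $U$ have the same total degree over $\partial U$. We now make them isomorphic.

By Lemma~\ref{lem:label}, the components of $M_1$ have admissible covers that induce on each $\Delta_\omega$ a subgroup which is deep for the second packing. Choose $\Theta^*<\Theta$ deep for both packings, and contained in the groups of all the elevations of $U$ to these covers. Let $U^*\to U$ be the corresponding cover. The last part of Theorem~\ref{thm:pack} gives admissible covers of the components of $M_1$ in which all cages are copies of $U^*$. Intersecting the two, we get admissible covers in which all cages are copies of $U^*$ and the induced subgroups $\Delta_\omega^*<\Delta_\omega$ are deep.

Apply the last part of Theorem~\ref{thm:pack} to $M_2$, with the subgroups $\Lambda'$, $\Delta_\omega^*$ and $\Theta^*$. Take copies of the resulting components to obtain a cover $M_3\to M_2$ of constant degree. Remove from $M_3$ the interiors of the covers of $Q$ and of $U$, and call the result $A$.

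Every component of $\partial A$ is a copy of a component of $\partial U^*$, and each component of $\partial U$ is covered by equally many components of the two kinds. Where we removed $U^*$, the manifold $A$ is locally the exterior of $U^*$. Where we removed a cover of $Q$, it is locally the interior of $U^*$. Hence we can glue the boundary components in pairs, by elements of $\G$, and get a hyperbolic manifold without boundary. Outside the cusps of the copies of the preimage of $V$ it is compact, so it is complete and has finite volume. We keep a component containing one of these copies.
\end{proof}

\section{Closed totally geodesic hypersurfaces}\label{sec:geod}

In this section we prove Theorem~\ref{thm:sets}. Its cusps may require different quadratic forms. To pass from one form to another, we make the closed manifolds of Section~\ref{sec:remove} appear as totally geodesic hypersurfaces one dimension higher.

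\subsection{Handles}

For each form we fix a convex cocompact subgroup $\Xi$ of an arithmetic lattice, and a compact connected submanifold of $\HH^n/\Xi$ whose interior contains a closed, two-sided, non-separating hypersurface. For instance, take the free product of the stabilizer of a wall with a loxodromic that pairs two small half-spaces on opposite sides of it. A \emph{handle of type $\Xi'$} is a copy of the preimage of this submanifold in $\HH^n/\Xi'$, for an admissible $\Xi'<\Xi$.

Connected manifolds that contain handles of the same type can be joined: cut each of them along the same elevation of the hypersurface, and glue them cyclically. The result is connected, and the cusps and the boundary are unchanged.

\begin{rem}\label{rem:handle}
In Theorem~\ref{thm:main}, let $J$ be a small half-space embedded in $\HH^n/\Lambda$ away from $V$. Conjugate $\Xi$ in $\G$ so that its limit set is very small and interior to $J$, and pass to a small finite-index subgroup $\Xi_1<\Gamma$. By Klein's combination theorem, $\Lambda*\Xi_1$ is geometrically finite with the same cusps as $\Lambda$. Any two deep subgroups of the factors are induced by a deep subgroup of the free product. Hence, for all deep $\Lambda'$ and $\Xi'$, we may require that a handle of type $\Xi'$ is attached to each copy of the preimage of $V$ through each lift of $J$. The same holds for finitely many half-spaces.

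If $\Lambda$ is convex cocompact, all this applies in any arithmetic lattice, since we may first pass to a finite-index normal subgroup of $\Lambda$ lying in a good one.
\end{rem}

\subsection{Extending the gluing locus}

A \emph{seam} is a pair $(\Delta,S)$, where $\Delta$ is a convex cocompact group, and $S$ is the smooth boundary of a $\Delta$-invariant region of $\HH^n$, with $S/\Delta$ compact.

\begin{lemma}\label{lem:seams}
Let $\Gamma$ be an arithmetic lattice. There are a finite union $B$ of convex cocompact manifolds covering $\HH^n/\Gamma$, and finitely many seams $(\Delta_i,S_i)$, with the following properties. Each $S_i/\Delta_i$ is embedded twice in $B$, by elements of $\G$, and all the images are disjoint. The images of the $\Delta_i$ form a malnormal collection in the group of each component of $B$. Switching along these pairs gives a manifold with a closed component.
\end{lemma}

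\begin{proof}
Run Section~\ref{sec:remove} in a good subgroup of $\Gamma$, omitting the pattern $(\Lambda,Y)$. All cusps of $M_3$ are then caged, and we can define labels for its cages too. The proof of Lemma~\ref{lem:label}, with smaller horoballs, shows that their stabilizers are convex cocompact. Let $B$ be the union of the quotients of $\HH^n$ by these stabilizers, one for each orbit. The complement of the cages in $M_3$, and so $A$, embeds in $B$.

Let $\tilde U$ be a lift of a cage, in either filling. The part of a label that comes from the other lifts is constant on $\tilde U$. So the partition of $\partial\tilde U$ according to labels depends only on the cage. Each part, with its stabilizer in $\Theta^*$, is a seam: the stabilizer is the intersection of $\Theta^*$ with the group of a label, so it is convex cocompact~\cite{SS}. Each orbit of seams occurs equally often on the two kinds of boundary of $A$. We pair these occurrences, and switching closes up $A$.

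Consider two distinct lifts of seams to the universal cover of a component of $B$. Either they belong to different lifts of patterns of the second packing, or they lie in the same $C_\omega$ and come from different lifts of cages of the first packing. In both cases no loxodromic preserves both, by Theorem~\ref{thm:pack}.
\end{proof}

Now let $\HH^n\subset\HH^{n+1}$ be given by $q\oplus\langle a\rangle$, with $a>0$ rational. Let $p\colon\HH^{n+1}\to\HH^n$ be the orthogonal projection. We extend the isometries of $\HH^n$ so that they preserve its two sides.

\begin{lemma}\label{lem:extend}
Let $(\Delta,S)$ be a seam of $\HH^n$, with $\Delta$ contained in an arithmetic lattice $\Gamma^+$ of $\HH^{n+1}$. Let $O$ be an invariant open neighbourhood of $S$, and set
\[
E=N_1(\HH^n)\cup p^{-1}(\HH^n\setminus O).
\]
There is a seam $(\Delta^+,S^+)$ of $\HH^{n+1}$, with $\Delta<\Delta^+<\Gamma^+$, such that $S^+\cap E=p^{-1}(S)\cap E$. Moreover, for $g\in\Delta^+\setminus\Delta$, the sets $E$ and $gE$ have disjoint closures in $\HH^{n+1}\cup\partial\HH^{n+1}$.
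\end{lemma}

\begin{proof}
The ideal points of $p^{-1}(S)$ outside $\partial\HH^n$ form two copies of $S$. Choose finitely many walls $W_i$ of $\HH^{n+1}$, each with one side called inner, such that the $\Delta$-translates of half-spaces contained in the inner sides cover these points. We can arrange that the closure of the inner side of $W_i$ is interior to a small half-space $J_i$, which is disjoint from $E$ and from its own $\Delta$-translates. Call \emph{standard} the $\Delta$-translates of the $W_i$ and of the $J_i$.

Let $Y_0$ be the union of $p^{-1}(S)\cap N_T(\HH^n)$ and of a $\Delta$-cocompact convex set $C\subset\HH^n$ containing $S$. For large $T$, it meets each $W_i$, and the rest of $p^{-1}(S)$ lies in the standard inner sides.

For a small finite-index subgroup $F_i<\Gamma^+_{W_i}$, the group $\Delta*F_i$ is convex cocompact, and its distinct translates of the hull of $W_i$ are disjoint. By Theorem~\ref{thm:sep}, the same holds for a finite-index subgroup of $\Gamma^+$ containing $\Delta$, for all $i$ at once. In that subgroup the orbit of each $W_i$ has bounded overlap.

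By Remark~\ref{rem:attach}, we can attach the orbits of $W_1,W_2,\dots$ to $(\Delta,Y_0)$, one after the other. We get a convex cocompact group $\Lambda$, acting cocompactly on a $D$-quasiconvex set $Y$ made of translates of $Y_0$ and of the $W_i$. The constant $D$ does not change if we work in a smaller finite-index subgroup containing $\Delta$. By the separability of $\Delta$ and of the sets $\Delta\Gamma^+_{W_i}$, we can therefore assume that all these translates, except $Y_0$ and the standard walls, are at distance more than $R$ from $C$. Here $R$ is as large as we like.

Let $\sigma$ be the shortest segment from $C$ to a point of one of these distant translates. At distance $R/2$ from $C$, it is within $D$ of a standard wall. For large $R$, it follows by compactness that $\sigma$ enters the corresponding standard half-space after a bounded time, at an angle bounded below. So all the distant translates miss $E$. If $g\in\Lambda\setminus\Delta$, apply this at both ends of the shortest segment from $C$ to $gC$. We find standard half-spaces $J$ and $J'$ such that the complements of $J$ and $gJ'$ have disjoint closures. These complements contain $E$ and $gE$.

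We now use labels again. A label chooses a side of each $\Lambda$-translate of the $W_i$. It also chooses a side of $g\,p^{-1}(S)$, whenever it chose the outer sides of all the $g$-translates of the standard walls. Points outside $Y$ have a locally constant label. Only two labels occur on $E$, one on each side of $p^{-1}(S)$. Let $\omega$ be one of them, and let $\Delta^+\supset\Delta$ be its stabilizer in $\Lambda$.

As in Lemma~\ref{lem:label}, the intersections of the hulls of the chosen sides form a locally finite family. Indeed, $p^{-1}(S)$ is quasiconvex, and a ball that is near $g\,p^{-1}(S)$ but far from $gY_0$ is far inside an inner side. Hence $\Delta^+$ acts cocompactly on the intersection of the convex set of $\omega$ with the hull of $Y$. So it is convex cocompact, and it acts cocompactly on the frontier of the closure of the set of points with label $\omega$. Smoothing this frontier away from $\Delta^+E$ gives $S^+$.
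\end{proof}

\begin{prop}\label{prop:hyper}
Let $a,b>0$ be rational. For all deep types of handles, there are closed hyperbolic $(n+1)$-manifolds $M_a$ and $M_b$, defined over the forms $q\oplus\langle a\rangle$ and $q\oplus\langle b\rangle$, that contain isometric closed, connected, two-sided totally geodesic hypersurfaces. Both are connected and contain a handle of the given type disjoint from the hypersurface.
\end{prop}

\begin{proof}
Choose arithmetic lattices $\Gamma_a$ and $\Gamma_b$ for the two forms, and apply Lemma~\ref{lem:seams} to a lattice of $q$ contained in both. Extend each seam by Lemma~\ref{lem:extend} to $(\Delta_i^a,S_i^a)$. We do so with a thin neighbourhood $O$, and inside a lattice that both embeddings of the seam conjugate into $\Gamma_a$.

Let $B\times\R$ be the $(n+1)$-manifold with the same groups as $B$. Near each of the two copies of the $i$-th seam, replace the quotient of $\HH^{n+1}\setminus E$ by the complement of $E/\Delta_i$ in $\HH^{n+1}/\Delta_i^a$. This is a Klein--Maskit combination. It gives a union $B_a\supset B$ of convex cocompact manifolds covering $\HH^{n+1}/\Gamma_a$, whose groups are the amalgams of those of $B$ with the $\Delta_i^a$ along the $\Delta_i$. The manifold $B_a$ contains two disjoint copies of each $S_i^a/\Delta_i^a$, which meet $B$ in the original seams. Define $B_b$ in the same way.

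Let $\Pi$ be the fundamental group of a component of $B_a\cup_BB_b$. It is the amalgam of a group of $B$ with copies of $\Pi_i=\Delta_i^a*_{\Delta_i}\Delta_i^b$. The edge groups are quasiconvex and malnormal in the vertex groups, by Lemmas~\ref{lem:seams} and~\ref{lem:extend}. So $\Pi$ is hyperbolic, and the $\Pi_i$ and the groups of $B_a$ and $B_b$ are quasiconvex in it~\cite{KhM}. It is virtually compact special by Wise's quasiconvex hierarchy theorem~\cite{W}. The copies of the $\Pi_i$ form a malnormal collection, because those of the $\Delta_i$ do.

By Theorem~\ref{thm:AW}(1), the components of $B_a\cup_BB_b$ have regular covers that are deep on $B_a$ and $B_b$, in the sense of Remark~\ref{rem:handle}. By Theorem~\ref{thm:AW}(2), we can refine them so that they induce the same subgroup on the two copies of each $\Pi_i$. Taking copies, we get a cover of constant degree, in which the elevations of the two copies of each extended seam can be paired. Switching along these pairs produces the same closed totally geodesic hypersurface $\Sigma$ in the cover of $B_a$ and in the cover of $B_b$. It covers the closed component of Lemma~\ref{lem:seams}.

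Only a compact part of $B_a$ is involved. Before switching, we use Theorem~\ref{thm:main} to embed this part of each component of the cover in a closed manifold of its own. By Remark~\ref{rem:handle}, we attach handles over all the lifts of a point of the closed component that is away from the seams. After switching, let $M_a$ be the component containing a chosen component of $\Sigma$. We obtain $M_b$ in the same way.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Let $N\in\mathcal N$, and let $f_N$ be the rational form of its translation lattice. By~\cite{LR,McR}, $N$ is similar to a cusp section of an arithmetic lattice of $f_N\oplus\langle1,-1\rangle$. By Lemma~\ref{lem:good}, we may take this lattice good. Apply Theorem~\ref{thm:main} and Remark~\ref{rem:handle} to the cusp group. We get a connected cusped manifold, all of whose cusp sections are similar to $N$, with a handle of any deep type.

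Diagonalize the forms $f_N$. Changing one diagonal entry at a time, we find a sequence $f_0,\dots,f_r$ of positive definite rational forms that includes all of them. Two consecutive forms $f_j\oplus\langle1,-1\rangle$ are extensions of one isotropic form of signature $(n-1,1)$, and $n-1\ge3$. So Proposition~\ref{prop:hyper} applies to them. Cut its two manifolds along the totally geodesic hypersurface, keep the pieces containing the handles, and glue these along one boundary component. The result is a compact connected manifold with totally geodesic boundary, possibly empty, which has a handle for each of the two forms. Take also one more cut piece for $f_0$, and leave its boundary free.

We have finitely many manifolds, so for each form we can choose a single type of handle that is deep enough for all of them. For each $j$, join all the manifolds that have a handle for $f_j$. The result is connected and complete, and has finite volume. Its boundary is non-empty, compact and totally geodesic, and its set of cusp sections is $\mathcal N$.
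\end{proof}

\end{document}
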